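# Convergence to a single equilibrium for the compressible Navier–Stokes equations with an arbitrary potential force

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite energy weak solution of the isentropic Navier–Stokes system in a bounded domain, driven by a time-independent Lipschitz potential, converges to one static state as $t\to\infty$. Earlier results required the relevant static states to be unique or isolated, and the case of a continuum of static states was open. The proof adapts the second linearization and the weighted kinetic energy of Castro, Córdoba and Lear to large weak solutions with vacuum.

## 1. Introduction

### 1.1 Setting

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain and let $F\in W^{1,\infty}(\Omega)$. We consider

$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\operatorname{div}\mathbb S+\rho\nabla F,\qquad u|_{\partial\Omega}=0,
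\end{aligned}\tag{1.1}
$$

where $\mathbb S=\mu_1\nabla u+\mu_2(\operatorname{div}u)\mathbb I$ with $\mu_1>0$ and $\mu_2\ge0$. The pressure is $p(r)=ar^\gamma$ or, more generally, any $p\in C^1[0,\infty)$ with

$$
p(0)=0,\qquad c\,r^{\gamma-1}\le p'(r)\le c^{-1}r^{\gamma-1},\qquad c>0,\quad \gamma>d/2. \tag{1.2}
$$

The enthalpy and the internal energy are
$$h(r)=\int_0^r\frac{p'(s)}{s}\,ds,\qquad e(r)=\int_0^rh(s)\,ds.$$

A *finite energy weak solution*, in the sense of Lions [14] and Feireisl–Novotný–Petzeltová [9], is a pair $(\rho,u)$ with the following properties.

1. $0\le\rho\in L^\infty(0,\infty;L^\gamma)$, $\rho|u|^2\in L^\infty(0,\infty;L^1)$ and $u\in L^2(0,\infty;H^1_0)$.
2. The equations (1.1) hold in distributions. So does
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)=(b(\rho)-\rho b'(\rho))\operatorname{div}u\tag{1.3}$$
for every $b\in C^1[0,\infty)$ that is constant for large arguments.
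3. The energy $E=\int_\Omega\big(\tfrac12\rho|u|^2+e(\rho)-\rho F\big)$ satisfies $E'+\int_\Omega\mathbb S:\nabla u\le0$ in distributions.

We use the standard representatives, for which $\rho$ is continuous in time with values in $L^1$ and $\rho u$ is weakly continuous with values in $L^{2\gamma/(\gamma+1)}$.

A *static state* is a function $\rho_*\ge0$ with $h(\rho_*)\in W^{1,\infty}(\Omega)$ and
$$\nabla p(\rho_*)=\rho_*\nabla F.\tag{1.4}$$

### 1.2 Previous results

It is known from Feireisl–Petzeltová [11] and Novotný–Straškraba [15] that all limit points of a trajectory are static. If every set $\{F>k\}$ is connected, there is only one static state of a given mass [10], and the trajectory converges to it [11]. Convergence also follows when the possible limits are isolated. Exponential rates were recently obtained by Kang–Peng–Xiong [13] and Song–Xiong [16] when the static state is bounded away from zero, in which case it is unique.

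If the potential has several wells, the fluid can rest in separate "lakes" with vacuum between them, and the mass of each lake is a free parameter. Even the static states with prescribed mass and prescribed energy can form a continuum; see Erban [7]. The arguments above do not prevent a solution from drifting along this continuum forever. Březina, Feireisl and Novotný [3, §1] write that the case in which the static problem "admits a continuum of solutions remains an outstanding open problem".

### 1.3 New results

**Theorem 1.** *Let $\Omega$ be a bounded Lipschitz domain, let $F\in W^{1,\infty}(\Omega)$ be arbitrary, and assume (1.2). For every finite energy weak solution there is a static state $\rho_\infty$ such that*
$$
\lim_{t\to\infty}\|\rho(t)-\rho_\infty\|_{L^\gamma(\Omega)}=0,\qquad \operatorname*{ess\,lim}_{t\to\infty}\int_\Omega\rho|u|^2=0 .
$$

There is no assumption on the level sets or critical points of $F$, and there may be infinitely many wells. No smallness and no pointwise bound on the density are required. This settles the problem for isentropic fluids throughout the range $\gamma>d/2$. We do not obtain a rate, and we do not treat pressure laws that violate (1.2) near vacuum, some of which are allowed in [3].

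Theorem 1 follows from a family of almost conserved quantities. For a static state $\rho_*$ define
$$
\Lambda(\rho\,|\,\rho_*)=\int_\Omega\Phi\big(\rho,h(\rho_*)\big)\,dx,\qquad \Phi(r,z)=\frac12\int_r^\infty\big(z-h(s)\big)_+^2\,ds .
$$
This functional is nonnegative, bounded, and Lipschitz in $\rho$ for the $L^1$ norm. It vanishes exactly when $\rho\ge\rho_*$ almost everywhere.

**Theorem 2.** *Under the same assumptions, let $\rho_*$ be any static state and put $\Lambda(t)=\Lambda(\rho(t)\,|\,\rho_*)$. There is a constant $C$ such that, for all $T\ge2$,*
$$
\Big|\int_{T+1}^{T+2}\Lambda\,dt-\int_T^{T+1}\Lambda\,dt\Big|\le C\int_{T-2}^{T+4}\|\nabla u\|_{L^2}^2\,dt .\tag{1.5}
$$

The continuity equation alone gives a bound linear in $\|\nabla u\|_{L^2}$, which is not known to be summable. The quadratic bound (1.5) is summable.

### 1.4 The idea

Castro, Córdoba and Lear [4], building on Elgindi [6], treat small perturbations of a stratified state of the damped Boussinesq system, which also has a continuum of equilibria. Their method has three parts:

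- They linearize a second time, around the undamped part of the solution itself.
- They control the rest by the dissipation, through the residual in the hydrostatic balance.
- They weight the kinetic energy by a function of the undamped part, to cancel a term that cannot otherwise be controlled.

We follow this plan. In [4] the undamped part is a horizontal average. Here it is replaced, on each time window, by a density $\sigma(x)$ with Lipschitz enthalpy (§§3–4). The residual is $\mathcal R=\rho\nabla F-\nabla p(\sigma)$ (§5). Up to quadratic terms,
$$\Lambda'=-\int Bu\cdot\mathcal R,\qquad B=(h(\rho_*)-h(\sigma))_+,$$
and this is cancelled by the derivative of the kinetic energy with weight $B$. Weak solutions are not known to satisfy a local energy balance, so we use a Moreau–Yosida type regularization of that energy (§6).

The functionals $\Lambda$ are smooth analogues of the Kružkov entropies adapted to steady states that are used for scalar conservation laws [2].

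## 2. Notation and tools

We write $\|\cdot\|_r$ for the $L^r(\Omega)$ norm and $r'$ for the conjugate exponent. Integrals with no indicated variable are over $\Omega$. We abbreviate $p=p(\rho)$ and put
$$D(t)=\|\nabla u(t)\|_2,\qquad \theta=1/\gamma,\qquad\kappa=2-\theta .$$
Constants $C$ depend only on $\Omega$, $F$, the pressure law, $\mu_1$, $\mu_2$ and $\sup_t\|\rho(t)\|_\gamma$, unless stated otherwise.

By (1.2), $r\approx p(r)^\theta$ and $|h(r)-h(s)|\approx|p(r)^{1-\theta}-p(s)^{1-\theta}|$. Moreover,
$$
|r-s|\le C|p(r)-p(s)|^\theta,\qquad |r-s|\,|h(r)-h(s)|\le C|p(r)-p(s)| .\tag{2.1}
$$

For $\lambda\ge1$ let $\omega_\lambda(z)=\min(|z|^2,\lambda|z|)$, and let $\omega=\omega_1$. Then $\omega\le\omega_\lambda$ and $\omega_\lambda(a+b)\le4\omega_\lambda(a)+4\omega_\lambda(b)$. The function $\omega$ is comparable to a convex function.

**Exponents.** Fix $\ell,q\in(2,\infty)$ such that, with $\nu=1-2/\ell$,
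$$
\frac12-\frac1d\le\frac1\ell,\qquad\theta+\frac1q\le\nu,\qquad\nu\Big(2+\frac2q\Big)\ge\kappa .\tag{2.2}
$$
For $d=3$ take $\ell=6$ and $1/q=1/2-3\theta/4$, which works because $\theta<2/3$. For $d=2$ take $\ell$ and $q$ large. Define $j$ by $1/j=1/q+1/\ell$. Then $\ell'<\gamma$, and the Sobolev and Hölder inequalities give
$$
\|u\|_\ell+\|\rho u\|_{\ell'}+\|\rho u\|_{j'}\le CD,\qquad\|\rho|u|^2\|_{q'}\le CD^2 .\tag{2.3}
$$

We use three published results.

**(T1) Bogovskii operator** ([12]; [8, Theorem 11.17]). Let $\langle f\rangle$ denote the mean of $f$. There is a linear operator $\mathcal B$ with $\operatorname{div}\mathcal Bf=f-\langle f\rangle$ which, for all $1<r<\infty$, is bounded from $L^r$ to $W_0^{1,r}$ and from $(W^{1,r'}(\Omega))^*$ to $L^r$. It maps mean-zero functions in $C_c^\infty(\Omega)$ into $C_c^\infty(\Omega)$. Taking $r'>d$ shows that $\|\mathcal Bf\|_1\le C\|f\|_1$.

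**(T2) Lipschitz truncation** ([1], [5]). There is $C_0=C_0(\Omega)$ such that for $\varphi\in H_0^1$ and $L>0$ there is a Lipschitz $w$, vanishing on $\partial\Omega$, with
$$
\|\nabla w\|_\infty\le C_0L,\qquad|\{w\ne\varphi\}|\le C_0L^{-2}\|\nabla\varphi\|_2^2,\qquad\|\nabla w\|_2\le C_0\|\nabla\varphi\|_2 .
$$

**(T3) Maximal operators** ([17, Chapters I–II]). The Hardy–Littlewood maximal operator $M$ on $\mathbb R^n$ is bounded on $L^2$ and of weak type $(1,1)$. The same holds for the maximal truncated singular integral of a kernel that is smooth away from $0$, homogeneous of degree $-n$, and of mean zero on the sphere.

**Renormalization.** Equation (1.3) extends to continuous, piecewise $C^1$ functions $b$ that are constant for large arguments, with $b'$ the right derivative. To see this, apply it to $\tau^{-1}\int_r^{r+\tau}b$ and let $\tau\to0$. Since $b$ is bounded and $u\in L^2H_0^1$, Hardy's inequality allows Lipschitz test functions that do not vanish on $\partial\Omega$. Hence, for Lipschitz $f=f(x)$,
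$$
\frac d{dt}\int\Gamma(\rho,f)=\int(\Gamma-\rho\,\partial_r\Gamma)(\rho,f)\operatorname{div}u+\int\partial_z\Gamma(\rho,f)\,u\cdot\nabla f\tag{2.4}
$$
whenever $\Gamma(r,z)$ is a finite sum of products $b(r)g(z)$ with $g\in C^1$. By approximation in $C^1$, (2.4) also holds for every $C^1$ function $\Gamma$ that vanishes for large $r$, locally uniformly in $z$.

**Test functions.** Let $W_0^{1,\infty}$ denote the Lipschitz functions vanishing on $\partial\Omega$. They are admissible spatial test functions in (1.1), since they are uniform limits of $C_c^\infty$ functions whose gradients converge boundedly almost everywhere.

The momentum equation can also be tested with any $\varphi$, compactly supported in time, such that
$$\varphi\in L^\infty_tW_0^{1,q},\qquad\operatorname{div}\varphi\in L^\infty_{t,x},\qquad\partial_t\varphi\in L^2_tL^j.\tag{2.5}$$
Indeed, mollify the equation in time. By (2.3), all terms other than the pressure gradient take values in $W^{-1,q'}$. By (T1) and duality, the mollified pressure takes values in $L^{q'}$. We can therefore test with $\varphi$, and then remove the mollification using (2.3) and $p\in L^\infty_tL^1$.

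**The time window.** In §§3–7 we fix $T\ge2$ and set
$$I_0=(T-2,T+4),\qquad I_1=(T-1,T+3),\qquad I=(T,T+2).$$
We assume that $\delta\in(0,1]$ satisfies $\int_{I_0}D^2dt\le\delta^2$, and we put
$$\lambda=\delta^{-2/q}.$$
No constant depends on $T$ or $\delta$.

## 3. High pressures

**Lemma 3.** *There is $K\ge1$, independent of $T$ and $\delta$, such that $Q=(p-K)_+$ satisfies*
$$
\sup_{t\in I_1}|\{p(t)\ge K\}|\le C\delta^2,\qquad\int_I\int\omega_\lambda(Q)\,dx\,dt\le C\delta^2 .\tag{3.1}
$$

*Proof.* Let $k,L\ge1$ and let $J\subset I_0$ be an open interval. Suppose that
$$L\,|\{p(t)\ge k\}|^{1/q}\le A\quad\text{for }t\in J .$$
Take $\zeta\in C_c^\infty(J)$ with $0\le\zeta\le1$ and $|\zeta'|\le2$. Put
$$b=\min((p-k)_+,L),\qquad v=\mathcal Bb,\qquad X=\iint\zeta^2pb\,dx\,dt<\infty.$$
We claim that there is $k_0\ge1$, depending only on the data, such that
$$X\le C(1+kA)\delta^2\quad\text{if }k\ge k_0,\tag{3.2}$$
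with $C$ independent of $k,L,A$.

We have $\|b\|_q\le A$, $b^2\le pb$ and $kb\le pb$. By (1.3),
$$\partial_tb=-\operatorname{div}(bu)+g,\qquad|g|\le CkL\,1_{\{p\ge k\}}|\nabla u| .$$
Thus $\|bu\|_j\le CAD$, and $\|g\|_r\le CkAD$ for $1/r=1/q+1/2$. The first condition in (2.2) gives $W^{1,j'}\subset L^{r'}$. By (T1),
$$\|\partial_tv\|_j\le CkAD,\qquad\|\nabla v\|_q\le CA,\qquad\|v\|_\ell+\|\nabla v\|_2\le C\|b\|_2 .$$
So $\zeta^2v$ satisfies (2.5), and testing with it gives
$$
\begin{aligned}
X={}&\iint\zeta^2\big(\langle b\rangle p-\rho\nabla F\cdot v\big)\,dx\,dt\\
&+\iint\Big(\zeta^2(\mathbb S-\rho u\otimes u):\nabla v-\rho u\cdot(2\zeta\zeta'v+\zeta^2\partial_tv)\Big)dx\,dt .
\end{aligned}
$$
By (2.3), the second line is at most $C\delta X^{1/2}+CkA\delta^2$.

For the first line, fix $t$. We have
$$\langle b\rangle\int p+\int_{\{p\le2k\}}\rho|v|\le Ck^\theta\|b\|_1\le Ck^{\theta-1}\int pb .$$
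Let $Y=\int_{\{p>2k\}}p$. Then $Y\le C$, and $Y\le\int pb$ because $b\ge1$ on this set. Since $\theta<1/\ell'$ and $1/\ell'>1/2$,
$$\int_{\{p>2k\}}\rho|v|\le Ck^{\theta-1/\ell'}Y^{1/\ell'}\|b\|_2\le Ck^{\theta-1/\ell'}\int pb .$$
For $k\ge k_0$ large, the first line is therefore at most $X/2$. This proves (3.2).

Apply (3.2) first with $k=k_0$, $L=1$, $J=I_0$, $A=|\Omega|^{1/q}$, and $\zeta=1$ on $I_1$. We obtain $\int_{I_1}\|b\|_2^2dt\le C\delta^2$. By (2.4), $|\frac d{dt}\|b\|_2^2|\le C\|b\|_2D$, so $\sup_{I_1}\|b\|_2^2\le C\delta^2$. This gives the first bound in (3.1) with $K=k_0+1$.

We may now apply (3.2) with $k=K$, $L=\lambda$, $J=I_1$, $A=C$, and $\zeta=1$ on $I$. Since $\omega_\lambda(Q)=Qb\le pb$, the second bound follows. ∎

## 4. A comparison state with Lipschitz enthalpy

Let $m=1/(1-\theta)$. If $P\ge0$ and $|\nabla P|\le CP^\theta$, then $P^{1/m}$ is Lipschitz. The next lemma is a stable version of this fact.

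**Lemma 4.** *Let $U\subset\mathbb R^n$ be a bounded Lipschitz domain. Suppose that $0\le P\le K$ and*
$$\nabla P=g+G_0+\operatorname{div}G_1\ \text{ in }U,\qquad|g|\le C_1P^\theta,\qquad G_0,G_1\in L^1(U).$$
*Then there is a $C$-Lipschitz function $H\ge0$ with $H^m\le K$ and*
$$\int_U|P-H^m|^2\le C\int_U\big(\omega(G_0)+\omega(G_1)\big),$$
*where $C=C(U,K,C_1,\theta)$.*

*Proof.* **Step 1: averaging kernels.** There are $r_0>0$ and finitely many nonnegative $\phi\in C_c^\infty(\mathbb R^n)$ of integral one with the following property. If $x,y\in U$ and $r=|x-y|\le r_0$, then for one of these $\phi$ we have $w+t\operatorname{supp}\phi\subset U$ at every point $(w,t)$, $t>0$, of the polygonal path
$$(y,0)\to(y,r)\to(x,r)\to(x,0).$$
Indeed, in a chart where $U$ lies above a Lipschitz graph, take $\phi$ supported in a unit ball centred far up the vertical axis. Then cover $\overline U$ by finitely many charts and interior balls.

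Extend $G_0,G_1$ by zero. Put $\psi=\nabla(z\phi(z))$ and
$$
N_0(w)=MG_0(w)+MG_1(w)+\sum_\phi\sup_{0<a<b}\Big|\int_a^b\!\!\int_{\mathbb R^n} G_1(w+tz):\psi(z)\,dz\,\frac{dt}t\Big| .
$$
Since $\psi$ has integral zero, the kernel $\int_0^\infty t^{-n-1}\psi(z/t)\,dt$ is of the type in (T3). The kernel $\int_a^\infty t^{-n-1}\psi(z/t)\,dt$ agrees with it for $|z|>Ca$ and is bounded by $Ca^{-n}$. Thus the sublinear map $(G_0,G_1)\mapsto N_0$ is bounded on $L^2$ and of weak type $(1,1)$.

Split each $G_i$ according to whether $|G_i|\le1$. Use the $L^2$ bound for the small parts. For the large parts, use the weak bound and the identity $\int_U\min(f,1)^2=\int_0^12s|\{f>s\}|\,ds$. This gives
$$\int_U\min(N_0,1)^2\le C\int_U\big(\omega(G_0)+\omega(G_1)\big).\tag{4.1}$$

**Step 2: a two-point inequality.** Let $U'$ be the set of Lebesgue points of $P$ at which $N_0<\infty$. It has full measure. Take $x,y\in U'$ with $0<r=|x-y|\le r_0$, and put
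$$A(w,t)=\int_{\mathbb R^n} P(w+tz)\phi(z)\,dz .$$
Differentiate $A$ along the path above, started and ended at a small height $\tau>0$. There are three contributions.

- The contribution of $g$ is at most $CA^\theta$, by Jensen's inequality.
- The contribution of $G_0$ is at most $C(MG_0(x)+MG_0(y))$.
- The contribution of $\operatorname{div}G_1$ is at most $Cr^{-1}MG_1(y)$ on the horizontal segment, which has length $r$. On the vertical segments it equals $\pm t^{-1}\int G_1(w+tz):\psi(z)\,dz$, whose integral over any subinterval is bounded by $N_0(w)$.

Along the path we can therefore write $A=Z+Z_1$, where $Z_1$ vanishes initially and
$$|Z'|\le CA^\theta,\qquad|Z_1|\le\beta:=C(N_0(x)+N_0(y)).$$
Since $0\le A\le Z+\beta$, the function $(Z+\beta)^{1/m}$ is $C$-Lipschitz in arclength. Letting $\tau\to0$ yields
$$P(x)\le\big((P(y)+\beta)^{1/m}+C|x-y|\big)^m .\tag{4.2}$$
After increasing $C$, this also holds for $|x-y|>r_0$, because $P\le K$.

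**Step 3: separating the errors.** For $a,\beta,s\ge0$,
$$
(a^{1/m}+s)^m+\beta\le\big((a+\beta)^{1/m}+s\big)^m\le(a^{1/m}+2s)^m+2^{m-1}\beta .\tag{4.3}
$$
The left inequality holds because $a\mapsto(a^{1/m}+s)^m$ has derivative at least $1$. For the right one, write $\alpha=a^{1/m}$ and $\alpha+\xi=(a+\beta)^{1/m}$. By convexity,
$$(\alpha+\xi+s)^m\le\tfrac12(\alpha+2s)^m+\tfrac12(\alpha+2\xi)^m,$$
and $(\alpha+2\xi)^m-\alpha^m=2m\int_0^\xi(\alpha+2t)^{m-1}dt\le2^m\beta$.

Apply the right inequality of (4.3) to (4.2), and then the left one. With $N=CN_0$ and a suitable $C_2$, we get
$$(P(x)-N(x))_+^{1/m}\le(P(y)+N(y))^{1/m}+C_2|x-y|\qquad(x,y\in U').$$
As in McShane's extension theorem, define
$$H(y)=\sup_{x\in U'}\Big((P(x)-N(x))_+^{1/m}-C_2|x-y|\Big)_+ .$$
Then $H$ is $C_2$-Lipschitz, $H^m\le K$, and $|P-H^m|\le\min(N,K)$ on $U'$. The lemma follows from (4.1). ∎

Define on $I$
$$\varepsilon(t)=\Big(\delta^2+D(t)^2+\int\omega_\lambda(Q(t))\Big)^{1/2}.$$
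By Lemma 3,
$$\int_I\varepsilon^2dt\le C\delta^2.\tag{4.4}$$

**Proposition 5.** *There is a time-independent $\sigma\ge0$ such that, with $\pi=p(\sigma)$,*
$$\pi\le K,\qquad\|h(\sigma)\|_{W^{1,\infty}}\le C,\qquad|\nabla\pi|\le C\pi^\theta,\tag{4.5}$$
$$\sup_{t\in \overline I}\|\min(p(t),K)-\pi\|_2\le C\delta,\qquad\int\omega_\lambda(p(t)-\pi)\le C\varepsilon(t)^2\ \text{ for a.e. }t\in I.\tag{4.6}$$

*Proof.* Let $P=\min(p,K)=p-Q$. By (1.3) and (1.1),
$$
\begin{aligned}
\partial_tP&=-\operatorname{div}(Pu)+g_0,\qquad|g_0|\le C|\nabla u|,\\
\nabla P&=\rho\nabla F+\operatorname{div}(\mathbb S-\rho u\otimes u-Q\mathbb I)-\partial_t(\rho u).
\end{aligned}
$$
We have $|\rho\nabla F|\le C(P^\theta+Q)$. Distinguishing $Q\le1$ from $Q>1$ gives
$$\rho|u|\le C|u|+C\omega(Q)+\rho|u|^2.$$
So the space-time gradient of $P$ has the form required by Lemma 4 on the Lipschitz domain $U=I\times\Omega$. By (2.3) and (3.1), $\int_U(\omega(G_0)+\omega(G_1))\le C\delta^2$.

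Let $H(t,x)$ be given by Lemma 4. Choose $t_0\in I$ with $\|P(t_0)-H(t_0)^m\|_2\le C\delta$, and put $\pi=H(t_0)^m$ and $\sigma=p^{-1}(\pi)$. Then (4.5) holds. By (2.4),
$$\Big|\frac d{dt}\|P-\pi\|_2^2\Big|\le C\|P-\pi\|_2\,D .$$
This gives the first bound in (4.6). The second follows from $p-\pi=(P-\pi)+Q$. ∎

## 5. The hydrostatic residual

Let $\eta\in C_c^\infty(I)$ be a translate of a fixed nonnegative function of integral one. Set
$$\bar\rho=\int_I\eta\rho\,dt,\qquad\mathcal R(t)=\rho(t)\nabla F-\nabla\pi,\qquad\overline{\mathcal R}=\bar\rho\nabla F-\nabla\pi .$$
For $\varphi\in W_0^{1,\infty}$, the momentum equation gives
$$\int\overline{\mathcal R}\cdot\varphi=\iint\Big(\eta\big(\mathbb S-\rho u\otimes u-(p-\pi)\mathbb I\big):\nabla\varphi-\eta'\rho u\cdot\varphi\Big)dx\,dt .$$
By (2.3), (4.4) and (4.6),
$$\Big|\int\overline{\mathcal R}\cdot\varphi\Big|\le C\big(\delta\|\nabla\varphi\|_2+\delta^2\|\nabla\varphi\|_\infty\big).\tag{5.1}$$

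It follows that
$$\Big|\int\overline{\mathcal R}\cdot\varphi\Big|\le C\big(\delta^2+\|\nabla\varphi\|_2^2\big)\qquad\text{if }\varphi\in H_0^1,\ \|\varphi\|_\infty\le K^\kappa .\tag{5.2}$$
Indeed, let $w$ be the truncation (T2) of $\varphi$ with $L=1$, and apply (5.1) to $w$. The difference $\varphi-w$ is bounded by $C$ and vanishes outside a set of measure at most $C\|\nabla\varphi\|_2^2$. Its contribution is controlled by (3.1) and the pointwise bound $|\overline{\mathcal R}|\le C+C\int_I\eta\,\omega(Q)\,dt$.

We also need an estimate at individual times.

**Lemma 6.** *For a.e. $t\in I$ with $\varepsilon=\varepsilon(t)\le1$, and all $\varphi\in H_0^1$,*
$$\Big|\int\mathcal R(t)\cdot\varphi\Big|\le C\Big(\varepsilon^2+\|\nabla\varphi\|_2^2+\varepsilon^{-\kappa}\int\rho(t)|\varphi|^2\Big).$$

*Proof.* By linearity we may assume that $\varphi$ has only one nonzero component. Put
$$N=\varepsilon+|p(t)-\pi|+\int_I\eta(s)|p(s)-\pi|\,ds,\qquad W=\omega(N)+\varepsilon^{-\kappa}\rho|\varphi|^2 .$$
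By (4.4), (4.6), (2.1) and Jensen's inequality,
$$\int\omega(N)\le C\varepsilon^2,\qquad|\rho-\bar\rho|\le CN^\theta .$$
We have $\theta+\kappa=2$, $\varepsilon\le\min(N,1)$ and $|\varphi|\le\varepsilon^\kappa+\varepsilon^{-\kappa}|\varphi|^2$. Therefore
$$N^\theta\min(N,1)^\kappa\le\omega(N),\qquad\min(\rho,N^\theta)\,|\varphi|\le W .\tag{5.3}$$

Let $\varphi_2$ be obtained by truncating the nonzero component of $\varphi$ to the interval $[-\pi^\kappa,\pi^\kappa]$. Let $\varphi_1=\varphi-\varphi_2$ and $\Sigma=\{|\varphi|>\pi^\kappa\}$. Both $\varphi_i$ lie in $H_0^1$. By (4.5), $|\nabla\pi^\kappa|\le C\pi$, so
$$|\varphi_1|\le|\varphi|1_\Sigma,\qquad|\nabla\varphi_1|\le(|\nabla\varphi|+C\pi)1_\Sigma,\qquad|\nabla\varphi_2|\le|\nabla\varphi|+C\pi1_\Sigma .$$

We claim that
$$(\rho|\varphi|+\pi^2)1_\Sigma+N^\theta|\varphi_2|\le CW.\tag{5.4}$$

*Where $\pi\le2N$*, we have $\rho\le CN^\theta$ and $\pi\le C\min(N,1)$. By (5.3), $\rho|\varphi|\le CW$ and $\pi^2+N^\theta\pi^\kappa\le C\omega(N)$.

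*Where $\pi>2N$*, we have $p\ge\pi/2$, so $N^\theta\le\pi^\theta\le C\rho$. By (5.3), $N^\theta|\varphi|\le CW$. At such points of $\Sigma$ we also have $|\varphi|>\pi^\kappa\ge\varepsilon^\kappa$, and hence
$$\pi^2=\pi^\theta\pi^\kappa\le C\rho|\varphi|\le C\varepsilon^{-\kappa}\rho|\varphi|^2 .$$
This proves (5.4).

Finally,
$$\int\mathcal R\cdot\varphi=\int\overline{\mathcal R}\cdot\varphi_2+\int(\rho-\bar\rho)\nabla F\cdot\varphi_2+\int\rho\nabla F\cdot\varphi_1+\int\pi\operatorname{div}\varphi_1 .$$
By (5.2) and (5.4), each term is bounded in absolute value by $C(\delta^2+\|\nabla\varphi\|_2^2+\int W)$. ∎

## 6. A weighted kinetic energy for weak solutions

**Proposition 7.** *Let $B=B(x)\ge0$ be Lipschitz. There is an absolutely continuous function $\mathcal K$ on $I$ such that, for a.e. $t\in I$,*
$$0\le\mathcal K\le CD^2,\qquad\Big|\mathcal K'-\int Bu\cdot\mathcal R\Big|\le C\varepsilon^2 .$$
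*Here $C$ also depends on an upper bound for $\|B\|_{W^{1,\infty}}$.*

*Proof.* **Step 1: definition.** With $C_0$ from (T2), let
$$V=\{v\in W_0^{1,\infty}(\Omega;\mathbb R^d):\ \|\nabla v\|_\infty\le C_0\lambda,\ \|\nabla v\|_q\le C_0\},$$
$$k_v(t)=\int B\Big(\rho u\cdot v-\frac12\rho|v|^2\Big)-\|\nabla v\|_2^{2+\kappa},\qquad\mathcal K(t)=\max_{v\in V}k_v(t).$$
The maximum is attained, because $V$ is compact in $C(\overline\Omega)$ and $v\mapsto k_v(t)$ is upper semicontinuous on it. For a.e. $t$,
$$k_v=\frac12\int B\rho|u|^2-J(v),\qquad J(v):=\frac12\int B\rho|u-v|^2+\|\nabla v\|_2^{2+\kappa}.$$
Since $0\in V$, this gives $0\le\mathcal K\le CD^2$.

**Step 2: differentiation.** Test the momentum equation with $Bv$ and the continuity equation with $B|v|^2/2$. For fixed $v\in V$ we get
$$
k_v'=\int Bv\cdot\mathcal R+\int\big(\rho u\otimes u-\mathbb S+(p-\pi)\mathbb I\big):\nabla(Bv)-\frac12\int\rho u\cdot\nabla(B|v|^2).\tag{6.1}
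$$
The right side is bounded by one integrable function of $t$, uniformly in $v\in V$. Thus $\mathcal K$ is absolutely continuous.

Almost every $t$ is both a point of differentiability of $\mathcal K$ and a Lebesgue point of the $L^1(\Omega)$-valued functions $\rho$, $p$, $\rho u$, $\rho u\otimes u$ and $\nabla u$. At such a time, (6.1) holds for all $v\in V$ simultaneously. Fix such a $t$ and a maximizer $v$ at that time. The function $\mathcal K-k_v$ is nonnegative and vanishes at $t$, so
$$\mathcal K'(t)=k_v'(t).$$

**Step 3: the maximizer is close to $u$.** We claim that
$$J(v)\le C\varepsilon^{2+\kappa}.\tag{6.2}$$
The maximizer minimizes $J$ on $V$. If $\varepsilon>1$, then $J(v)\le J(0)\le CD^2$, which suffices.

Suppose $\varepsilon\le1$. Let $w$ be the truncation (T2) of $u(t)$ at the level $L=\varepsilon^{-2/q}\in[1,\lambda]$. Then $\|\nabla w\|_q^q\le C_0^qL^{q-2}\varepsilon^2\le C_0^q$, so $w\in V$. The set $Z=\{w\ne u\}$ has measure at most $C\varepsilon^2/L^2$. Since $p\le K+L+\omega_\lambda(Q)/L$,
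$$\int_Z(1+p)\le C\varepsilon^2/L=C\varepsilon^{2+2/q}.$$
As $1/\nu<\gamma$, we have $\rho^{1/\nu}\le C(1+p)$. Hölder's inequality and the last condition in (2.2) give
$$\int\rho|u-w|^2\le\Big(\int_Z\rho^{1/\nu}\Big)^\nu\|u-w\|_\ell^2\le C\varepsilon^{\nu(2+2/q)+2}\le C\varepsilon^{2+\kappa}.$$
Also $\|\nabla w\|_2\le C\varepsilon$. Hence $J(v)\le J(w)\le C\varepsilon^{2+\kappa}$, proving (6.2).

**Step 4: the errors.** By (6.2) and the definition of $V$,
$$\|\nabla v\|_2+\|\nabla(Bv)\|_2\le C\varepsilon,\qquad\|\nabla(Bv)\|_q\le C,\qquad\|\nabla(Bv)\|_\infty\le C\lambda .$$
The convective and viscous terms in (6.1) are therefore $O(\varepsilon^2)$, by (2.3). So is the pressure term, by (4.6): use the $L^2$ bound on $\nabla(Bv)$ where $|p-\pi|\le\lambda$, and the $L^\infty$ bound elsewhere. The last term in (6.1) is bounded by
$$C\|\rho\|_\gamma\|u\|_\ell\|v\|_\ell\|v\|_{W^{1,q}}\le C\varepsilon^2 .$$

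It remains to bound $\int\mathcal R\cdot\varphi$ for $\varphi=B(u-v)$. By (6.2),
$$\|\nabla\varphi\|_2\le C\varepsilon,\qquad\int\rho|\varphi|^2\le C\varepsilon^{2+\kappa}.$$
If $\varepsilon\le1$, Lemma 6 gives $|\int\mathcal R\cdot\varphi|\le C\varepsilon^2$. If $\varepsilon>1$, the same bound follows from $\|\mathcal R\|_{\ell'}\|\varphi\|_\ell\le C\varepsilon$. ∎

## 7. Proof of Theorem 2

Constants may now depend on $\rho_*$. Since $\Lambda$ is bounded, (1.5) is trivial if $\int_{I_0}D^2dt>1$. It therefore suffices to bound its left side by $C\delta^2$ for every $\delta$ as in §2.

Let $f=h(\rho_*)\ge0$. Equation (1.4) reads $\rho_*\nabla(f-F)=0$, so
$$\nabla f=\nabla F\quad\text{a.e. on }\{f>0\}.\tag{7.1}$$
Define
$$
\begin{aligned}
R(r,z)&=\partial_z\Phi=\int_r^\infty(z-h(s))_+\,ds,\\
\Pi(r,z)&=\Phi-r\,\partial_r\Phi=\int_r^\infty(z-h(s))_+\,p'(s)\,ds .
\end{aligned}
$$
Both vanish when $z=0$. By (2.4) and (7.1),
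$$\Lambda'=\int\Pi(\rho,f)\operatorname{div}u+\int R(\rho,f)\,u\cdot\nabla F .\tag{7.2}$$

We linearize this identity around the state $\sigma$ of Proposition 5. Put
$$B=(f-h(\sigma))_+ .$$
By (4.5), $\|B\|_{W^{1,\infty}}\le C$. As a function of $y=h(r)$ and $z$, $\Pi$ is $C^1$, with
$$\partial_y\Pi=-r(z-y)_+,\qquad\partial_z\Pi=R+r(z-y)_+ .$$
Since $\sigma\nabla h(\sigma)=\nabla\pi$, the chain rule and (7.1) give
$$\nabla\big[\Pi(\sigma,f)\big]=R(\sigma,f)\nabla F+B(\sigma\nabla F-\nabla\pi).$$
Multiply by $u$, integrate by parts, and combine with (7.2). The result is
$$\Lambda'+\int Bu\cdot\mathcal R=\int a_1\operatorname{div}u+\int a_2\,u\cdot\nabla F,\tag{7.3}$$
where
$$
\begin{aligned}
a_1&=\Pi(\rho,f)-\Pi(\sigma,f),\\
a_2&=R(\rho,f)-R(\sigma,f)+B(\rho-\sigma)=\int_\sigma^\rho\big[B-(f-h(s))_+\big]ds .
\end{aligned}
$$

We have $|a_1|\le C\min(|p-\pi|,1)$, so $\|a_1\|_2\le C\varepsilon$ by (4.6). By (2.1),
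$$|a_2|\le|\rho-\sigma|\min\big(|h(\rho)-h(\sigma)|,\|f\|_\infty\big)\le C\min(|p-\pi|,1+\rho).$$
Where $|p-\pi|>1$ we have $1+\rho\le C|p-\pi|$. Treating that set and its complement separately gives
$$|a_2||u|\le C\big(\omega(p-\pi)+(1+\rho)|u|^2\big).$$
Thus the right side of (7.3) is $O(\varepsilon^2)$.

Let $\mathcal K$ be given by Proposition 7 for this $B$. The terms $\int Bu\cdot\mathcal R$ cancel, and
$$|(\Lambda+\mathcal K)'|\le C\varepsilon^2\quad\text{a.e. on }I .$$
By (4.4), the oscillation of $\Lambda+\mathcal K$ on $I$ is at most $C\delta^2$. Moreover, $\mathcal K\ge0$ and $\int_I\mathcal K\,dt\le C\delta^2$. Comparing the integrals over the two halves of $I$ proves (1.5). ∎

## 8. Proof of Theorem 1

**Limit points.** For large $T$, apply Proposition 5 with
$$\delta_T^2=\frac1T+\int_{T-2}^{T+4}D^2dt\longrightarrow0,$$
and call the resulting state $\sigma_T$. Use (2.1) and (4.6) on $\{p<K\}$. On the complement, use (3.1) and the $L^\gamma$ bound on $\rho$. This gives
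$$\sup_{T\le t\le T+2}\|\rho(t)-\sigma_T\|_1\longrightarrow0 .\tag{8.1}$$

By (4.5) and the Arzelà–Ascoli theorem, every sequence $T_n\to\infty$ has a subsequence along which $\sigma_{T_n}$ converges uniformly to some $\rho_*$ with Lipschitz enthalpy. By (8.1), $\rho(T_n)$ and the averages $\bar\rho$ of §5 converge to $\rho_*$ in $L^1$. Passing to the limit in (5.1) gives (1.4). So the trajectory is precompact in $L^1$ as $t\to\infty$, and all its limit points are static states.

**Uniqueness of the limit.** Let $\rho_1$ and $\rho_2$ be limit points, and put $\Lambda(t)=\Lambda(\rho(t)\,|\,\rho_1)$. Since $D\in L^2(0,\infty)$, Theorem 2 shows that the sequence $\int_n^{n+1}\Lambda\,dt$ converges. By (8.1), the oscillation of $\Lambda$ on $[n,n+1]$ tends to zero. Hence $\Lambda(t)$ converges, and
$$\Lambda(\rho_2\,|\,\rho_1)=\lim_{t\to\infty}\Lambda(t)=\Lambda(\rho_1\,|\,\rho_1)=0 .$$
Thus $\rho_2\ge\rho_1$, and by symmetry $\rho_1=\rho_2$. We conclude that, for a single static state $\rho_\infty$, we have $\rho(t)\to\rho_\infty$ in $L^1$ and $\sigma_T\to\rho_\infty$ uniformly.

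**Convergence of the energy.** By (1.2), $|e(r)-e(s)|\approx|p(r)-p(s)|$. So (4.4) and (4.6) imply
$$\int_T^{T+2}\|e(\rho)-e(\sigma_T)\|_1\,dt\le C\delta_T .$$
Together with (2.3), this yields
$$\int_T^{T+1}E\,dt\longrightarrow E_\infty:=\int\big(e(\rho_\infty)-\rho_\infty F\big).$$
Outside a null set of times, $E$ is nonincreasing, so $E(t)\to E_\infty$ there. Fatou's lemma gives $\liminf\int e(\rho(t))\ge\int e(\rho_\infty)$. Hence, along those times,
$$\int\rho|u|^2\to0,\qquad\int e(\rho(t))\to\int e(\rho_\infty).$$
By Scheffé's lemma, $e(\rho(t))\to e(\rho_\infty)$ in $L^1$. Since $|r-s|^\gamma\le C|e(r)-e(s)|$, we get $\rho(t)\to\rho_\infty$ in $L^\gamma$ along those times. This extends to all times, because $\rho$ is continuous in $L^1$ and the $L^\gamma$ norm is lower semicontinuous under $L^1$ convergence. ∎
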